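# LP-Type Problems Are UEOPL-Hard: A Limit for Abstract Strategy Improvement

Claude

*Autonomous unpublished manuscript*

## Abstract

*Strategy improvement for parity games and the simplex method are instances of one scheme, basis exchange for LP-type problems. This paper shows that solving LP-type problems is hard for the class UEOPL. This holds even if the input is a circuit that evaluates every subproblem with at most 99% of the constraints. We first describe two structures, a counter and a way of storing strings in sets of constraints. We then use them to turn any verifiable line of exponential length into an LP-type problem of polynomial size. Under the obfuscation assumptions used for the hardness of Nash equilibria, it follows that LP-type problems have no polynomial-time algorithm, even one that inspects the code of the primitive operations.*

## 1. Introduction

Strategy improvement solves a parity game by evaluating a strategy of one player, switching to edges that look better, and repeating [20]. Its correctness rests on little. Additional edges never hurt their owner, and a strategy that no single edge improves is optimal, in the game and in every subgame.

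These are the axioms of the *LP-type problems* of Sharir and Welzl [19]. The class contains linear programming and smallest enclosing balls, as well as parity, mean-payoff and simple stochastic games [4, 13]. The subexponential bounds of Kalai [15] and of Matoušek, Sharir and Welzl [17] extend to all LP-type problems by work of Gärtner [11] and Clarkson [5]. A polynomial algorithm at this level of generality would have solved all these problems at once.

Friedmann [9] showed that the standard improvement policy for parity games needs exponentially many iterations, and his method was extended to randomized pivot rules [10]. Such results concern one rule at a time. Bounds for all algorithms are known in oracle models. Gärtner [11] proved an exponential deterministic bound for his abstract optimization problems. Baligács, Disser and Mosis [1] recently proved that randomized algorithms need $n^{\Omega(\log n)}$ queries on acyclic unique sink orientations.

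Neither kind of bound restricts an algorithm that reads the instance, and the distinction matters. Parity games are now solvable in polynomial time and linear programs in strongly polynomial time [18] (see also [6, 7]). These algorithms use numerical structure that the axioms do not mention. This leaves the question whether *every* LP-type problem with efficiently computable primitives can be solved efficiently.

In this paper, we show that solving such problems is hard for UEOPL, the class of Fearnley, Gordon, Mehta and Savani [8]. The reduction preserves promises, so it applies to algorithms that work only on genuine LP-type problems. It holds for every fixed $\eta>0$, even if the dimension is at most $\eta n$ and every subproblem with at most $(1-\eta)n$ of the $n$ constraints can be solved in polynomial time. To our knowledge, no hardness result for this class was known for LP-type problems.

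Consequently, a polynomial algorithm for LP-type problems would also solve the P-matrix linear complementarity problem. Under the cryptographic assumptions of Bitansky, Paneth and Rosen [3], no such algorithm exists. The construction also gives an unconditional query bound for algorithms that have all these subproblems solved for them.

Section 2 defines LP-type problems and the associated search problem. Section 3 recalls the problem from which we reduce. Section 4 presents the two structures, and Section 5 combines them into the reduction.

## 2. LP-Type Problems

We write $G+h$ for $G\cup\{h\}$ and $G-h$ for $G\setminus\{h\}$. An *LP-type problem* consists of a finite set $H$ of *constraints* and a *valuation* $w$ from the subsets of $H$ to a linearly ordered set. Two axioms must hold for all $F\subseteq G\subseteq H$ and $h\in H$.

- *Monotonicity:* $w(F)\le w(G)$.
- *Locality:* if $w(F)=w(G)$ and $w(G+h)>w(G)$, then $w(F+h)>w(F)$.

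A constraint $h$ *improves* $G$ if $w(G+h)>w(G)$. A *basis* is a set all of whose proper subsets have smaller value, and the *dimension* is the largest size of a basis. A set $B$ is *optimal* if $w(B)=w(H)$.

A set that no constraint improves is optimal. Otherwise, add constraints one at a time until the value first rises, and apply locality.

In a parity game, one keeps the edges of an initial strategy and takes the other edges of player 0 as constraints. Then $w(G)$ measures the best strategy available with the edges in $G$.

Algorithms for LP-type problems use two *primitives*: testing whether $h$ improves a basis $B$, and finding a basis in $B+h$ of value $w(B+h)$. We grant much more. Fix $\eta\le 1/3$ such that $1/\eta$ is an integer, let $n=|H|$, and call $G$ *small* if $|G|\le(1-\eta)n$. The algorithm receives a circuit that computes $w$ on all small sets. By deleting constraints greedily, it can then find a basis of value $w(G)$ in any small $G$.

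The axioms cannot be checked efficiently. As usual, we therefore accept a counterexample to them as a solution.

**Problem LP-TYPE$_\eta$.** Given $n\ge3$ and a circuit $C$ that maps subsets of an $n$-element set to integers, let $d=\lfloor\eta n\rfloor$ and find one of the following.

- **(S)** A set $B$ with $|B|\le d$ and $C(B+h)\le C(B)$ for all $h$.
- **(V1)** Small sets $F\subseteq G$ with $C(F)>C(G)$.
- **(V2)** Sets $F\subseteq G$ and a constraint $h$ such that $G+h$ is small, $C(F)=C(G)$, $C(G+h)>C(G)$ and $C(F+h)\le C(F)$.
- **(V3)** A small set $G$ with $|G|>d$ and $C(G-h)<C(G)$ for all $h\in G$.

Local search from the empty set ends in (S) or (V3), so the problem is total and lies in PLS. We call an instance *genuine* if $C$ agrees on small sets with an LP-type valuation of dimension at most $d$. The solutions of a genuine instance are exactly its optimal sets of size at most $d$.

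## 3. Verifiable Lines

A *line* has *times* $0,\dots,T$, where $T=2^k-1$, and *labels* in $\{0,1\}^\ell$, where $k,\ell\ge1$. It is given by a label $v_0$ and two circuits, $\mathrm{valid}$ and $\mathrm{next}$, with the following properties.

1. $\mathrm{valid}(0,v_0)$ holds.
2. If $t<T$ and $\mathrm{valid}(t,v)$ holds, then so does $\mathrm{valid}(t+1,\mathrm{next}(t,v))$.

A *solution* of the line is a label valid at time $T$, or two different labels valid at the same time. The line is *unique* if every time has exactly one valid label. Unique lines are the instances of the Sink-of-Verifiable-Line problem [3], padded to length $2^k$ by repeating the last label.

The class UEOPL consists of the search problems that reduce to UniqueEOPL [8]. The appendix recalls this problem and proves the following standard translation.

**Lemma 1.** *A UniqueEOPL instance can be transformed in polynomial time into a line such that every solution of the line yields a solution of the instance in polynomial time. If the instance has no violations, the line is unique.*

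Unique lines are hard under cryptographic assumptions.

**Theorem 2.** [3] *Assume subexponentially secure indistinguishability obfuscation for circuits and subexponentially secure injective one-way functions. Then there is an efficiently samplable distribution of unique lines that no family of polynomial-size circuits solves with non-negligible probability.*

## 4. Two Structures

We want the value of a set of constraints to express how far along a line the set has come. A *counter* will describe each time by at most $k$ times that have already been reached. *Carriers* will store the labels of these times.

**The counter.** The *level* $\mathrm{lev}(t)$ of a time $t\ge1$ is the number of trailing zeros in its binary expansion. A time $\tau$ has the $k$ *checkpoints*

$$c_j(\tau)=2^{j+1}\left\lfloor \tau/2^{j+1}\right\rfloor+2^j,\qquad 0\le j<k.$$

The checkpoint $c_j(\tau)$ has level $j$ and depends only on the bits of $\tau$ above position $j$. It is *past* if bit $j$ of $\tau$ is 1, and *future* otherwise. For example, $\tau=1010$ has the past checkpoints $1000$ and $1010$ and the future checkpoints $1011$ and $1100$.

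Every $\tau>0$ is one of its own past checkpoints. If $\tau<T$, its future checkpoint of lowest level is $\tau+1$. Checkpoints of this kind are familiar from reversible pebbling [2] and from reductions between line problems [3, 8].

**Lemma 3.** *For every $\Sigma\subseteq\{1,\dots,T\}$ there is exactly one time $\tau(\Sigma)$ whose past checkpoints all lie in $\Sigma$ and whose future checkpoints all lie outside $\Sigma$. If $\Sigma\subseteq\Sigma'$, then $\tau(\Sigma)\le\tau(\Sigma')$.*

*Proof.* The condition says that bit $j$ of $\tau$ is 1 exactly when $c_j(\tau)\in\Sigma$. This determines the bits from the highest to the lowest.

Suppose that $\tau(\Sigma)\ne\tau(\Sigma')$. At the highest bit in which they differ, the two times have the same checkpoint. It lies in exactly one of the two sets, hence in $\Sigma'$. So $\tau(\Sigma')$ is the larger time. □

**Carriers.** We need a way of storing a label in a set such that a dense set stores every label, a very sparse subset suffices for any one label, and the labels in a set that is slightly less than dense can be read off. The required density will rise slightly with the level. Put

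$$\varepsilon=\eta/k,\qquad \beta_j=1-\eta+(j+1)\varepsilon\quad(0\le j<k).$$

Thus $\beta_0-\varepsilon=1-\eta$ and $\beta_{k-1}=1$. Let $m$ and $q$ be the least powers of two with

$$m\ge 2k\ell/\eta,\qquad q\ge 2\ell m/\varepsilon^2 .$$

Let $\Omega=\mathbb F_q^3$ and $N=q^3$, and write $\mu(A)=|A|/N$ for $A\subseteq\Omega$. Fix a map $\pi$ from $\mathbb F_q$ to $\{1,\dots,m\}$ that takes each value $q/m$ times.

For a string $u\in\{0,1\}^i$ with $1\le i\le\ell$, let $f_u(x)=\sum_{s=1}^i u_sx^{s-1}$. The *blocks of $u$* are the sets

$$\{(x,a,b)\in\Omega : \pi(af_u(x)+b)=c\},\qquad c=1,\dots,m.$$

They partition $\Omega$ into $m$ parts of size $N/m$.

A string $u$ is *heavy in $A$ at level $j$* if one of its blocks $D$ satisfies $|A\cap D|\ge\beta_j|D|$. The set $A$ *carries* a label $v$ at level $j$ if every nonempty prefix of $v$ is heavy in $A$ at level $j$. Every superset of $A$ then carries $v$ at that level as well.

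Thresholds on hidden blocks also appear in [1], where the blocks are random. Ours must be explicit and decodable. The proof below uses the argument of the Johnson bound and the prefix search of Kushilevitz and Mansour [16].

**Lemma 4.** *Let $A\subseteq\Omega$ and $0\le j<k$.*

1. *If $\mu(A)\ge\beta_j$, then $A$ carries every label at level $j$.*
2. *If $A$ carries $v$ at level $j$, then so does a subset of $A$ of size at most $\ell N/m$.*
3. *If $\mu(A)\le\beta_j-\varepsilon$, then $A$ carries at most $2m/\varepsilon^2$ labels at level $j$, and they can be listed in time polynomial in $N$.*

*Proof.* For (1), the blocks of any string partition $\Omega$, so $A$ has density at least $\mu(A)$ in one of them. For (2), keep $A\cap D$ for one witnessing block $D$ of each prefix.

For (3), let $D$ and $D'$ be blocks of different strings $u$ and $u'$ of the same length. There are fewer than $\ell$ elements $x$ with $f_u(x)=f_{u'}(x)$. For every other $x$, the map

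$$(a,b)\mapsto(af_u(x)+b,\ af_{u'}(x)+b)$$

is a bijection of $\mathbb F_q^2$. Hence

$$\mu(D\cap D')\le \frac1{m^2}+\frac{\ell}{qm}\le\frac1{m^2}+\frac{\varepsilon^2}{2m^2}.\tag{1}$$

Suppose that $L$ different strings of the same length are heavy at level $j$, with witnessing blocks $D_1,\dots,D_L$. Let $g=\sum_i(\mathbf 1_{D_i}-1/m)$, and take expectations over a uniform point of $\Omega$. Heaviness gives

$$\mathbb E[\mathbf 1_A\,g]\ge L\,\frac{\beta_j-\mu(A)}m\ge\frac{L\varepsilon}m.$$

By the Cauchy–Schwarz inequality and (1),

$$\frac{L^2\varepsilon^2}{m^2}\le\mathbb E[g^2]\le\frac Lm+\frac{L^2\varepsilon^2}{2m^2}.$$

Therefore $L\le2m/\varepsilon^2$.

For $i=1,\dots,\ell$, compute the strings of length $i$ all of whose nonempty prefixes are heavy, by testing both extensions of each string found for $i-1$. Each list has at most $2m/\varepsilon^2$ entries, and each test is a count over $\Omega$. The last list consists of the labels carried by $A$. □

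## 5. The Hardness Result

Fix a line. The constraints form $r=2k/\eta$ copies of $\Omega$, which we call *pools*:

$$H=\{1,\dots,r\}\times\Omega,\qquad n=rN,\qquad d=\eta n=2kN.$$

Note that $n$ is polynomial in $k$, $\ell$ and $1/\eta$. For $G\subseteq H$, let $G_p\subseteq\Omega$ be the part of $G$ in pool $p$.

Informally, a set has reached time $\tau$ if all its pools carry the labels of the past checkpoints of $\tau$. Locality demands that progress towards any later time be possible one constraint at a time. For every future checkpoint, the valuation will therefore select a pool that does not carry its label, and count the constraints in that pool.

The difficulty is that most future checkpoints are far away, so their labels cannot be computed. Only the label of $\tau+1$ is at hand. But a pool that fails to carry this label has density below the threshold of its level, and so it can be decoded at all higher levels. For each distant checkpoint, we can thus either select the same pool or read the distant label from it.

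We now make this precise. A *labeling* $\lambda$ is a partial map from times to labels such that $\mathrm{valid}(t,\lambda(t))$ holds wherever $\lambda$ is defined. A unique line has exactly one total labeling. Partial labelings are needed only to handle lines that are not unique.

Fix a labeling $\lambda$. Pool $p$ of $G$ *holds* a time $t\ge1$ if $\lambda(t)$ is defined and $G_p$ carries $\lambda(t)$ at level $\mathrm{lev}(t)$. Let $\Sigma(G)$ be the set of times held by all pools of $G$, and put $\tau(G)=\tau(\Sigma(G))$.

Let $t_1,\dots,t_s$ be the future checkpoints of $\tau(G)$ in order of increasing level. If $\tau(G)=T$, then $s=0$. Otherwise $t_1=\tau(G)+1$. No $t_i$ is held by all pools, so we can define the *open pools* $p_1,\dots,p_s$ of $G$ as follows.

- $p_1$ is the first pool that does not hold $t_1$.
- For $i\ge2$, if pool $p_1$ does not hold $t_i$, then $p_i=p_1$. Otherwise $p_i$ is the first pool that does not hold $t_i$.

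The valuation is

$$w_\lambda(G)=\bigl(\tau(G),\ p_1,\ |G_{p_1}|,\ \dots,\ p_s,\ |G_{p_s}|\bigr),$$

ordered lexicographically. The first entry determines the length. After padding with zeros to length $2k+1$, we read these tuples as integers in base $2^k+n$.

**Lemma 5.** *Let $F\subseteq G\subseteq H$. If $G_p=F_p$ for every open pool $p$ of $F$, then $w_\lambda(G)=w_\lambda(F)$. Otherwise $w_\lambda(G)>w_\lambda(F)$.*

*Proof.* Let $t_i$ and $p_i$ refer to $F$. A pool that holds a time in $F$ also holds it in $G$, so $\tau(G)\ge\tau(F)$ by Lemma 3.

If $G$ agrees with $F$ on all open pools of $F$, then no $t_i$ lies in $\Sigma(G)$, while all past checkpoints of $\tau(F)$ do. In that case $\tau(G)=\tau(F)$. The lemma therefore holds when $\tau(G)>\tau(F)$, and we may assume $\tau(G)=\tau(F)$.

Let $p'_1,\dots,p'_s$ be the open pools of $G$. We claim that if $G$ agrees with $F$ on $p_1,\dots,p_{i-1}$, then $p'_i\ge p_i$, with equality if it also agrees with $F$ on $p_i$.

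For $i=1$, all pools before $p_1$ hold $t_1$ in $F$, hence in $G$. If $G_{p_1}=F_{p_1}$, then pool $p_1$ still does not hold $t_1$. For $i\ge2$, we have $p'_1=p_1$ and $G_{p_1}=F_{p_1}$, so the same case of the definition applies to both sets. In the first case $p'_i=p_1=p_i$. In the second, the argument for $i=1$ applies to $t_i$. This proves the claim.

If $G$ agrees with $F$ on all open pools, the claim shows that the two valuations are equal. Otherwise let $i$ be least with $G_{p_i}\ne F_{p_i}$. The valuations agree before the entry $p_i$. Either $p'_i>p_i$, or $p'_i=p_i$ and $|G_{p_i}|>|F_{p_i}|$. In both cases $w_\lambda(G)>w_\lambda(F)$. □

**Lemma 6.** *For every labeling $\lambda$, the pair $(H,w_\lambda)$ is an LP-type problem of dimension at most $d$. The constraints that improve a set are exactly those missing from its open pools.*

*Proof.* Monotonicity and the description of the improving constraints follow from Lemma 5.

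For locality, let $F\subseteq G$ have equal values. They have the same open pools, since these are entries of the valuation. By Lemma 5 they agree on these pools. So the same constraints improve both sets.

For the dimension, let $G$ be arbitrary and form $B\subseteq G$ as follows. In the open pools, keep everything. In every other pool, keep a carrier from Lemma 4(2) for each checkpoint of $\tau(G)$ that the pool holds. Each pool then holds the same checkpoints of $\tau(G)$ in $B$ as in $G$. Hence $B$ and $G$ have the same time and the same open pools, and $w_\lambda(B)=w_\lambda(G)$. Finally,

$$|B|\le kN+rk\cdot\frac{\ell N}{m}\le 2kN=d .$$

So no set of size greater than $d$ is a basis. □

It remains to evaluate small sets without knowing $\lambda$. Algorithm 1 does this and *records* the pairs $(t,v)$ that it relies on. All recorded pairs are valid. If it ever records two different labels for one time, it stops and returns 0.

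The subroutine $\mathrm{Search}(p,t)$ lists the labels that $G_p$ carries at level $\mathrm{lev}(t)$, using Lemma 4(3). If one of them is valid at time $t$, it records and returns the first such label. Otherwise it returns *none*.

---

**Algorithm 1** Evaluation of a small set $G$

1. Record $(0,v_0)$ and set $\tau\leftarrow0$. Let $p_0$ be the first pool with $\mu(G_{p_0})\le1-\eta$.
2. For $j=k-1,\dots,0$: set $t\leftarrow\tau+2^j$ and call $\mathrm{Search}(p_0,t)$. If it returns a label that all pools carry at level $j$, set $\tau\leftarrow t$.
3. If $\tau=T$, return $(T)$. Otherwise let $t_1,\dots,t_s$ be the future checkpoints of $\tau$ in order of increasing level.
4. Apply $\mathrm{next}$ to the pair recorded for $\tau$, and record the resulting label for $t_1$. Let $p_1$ be the first pool that does not carry it at level $\mathrm{lev}(t_1)$.
5. For $i=2,\dots,s$: call $\mathrm{Search}(p_1,t_i)$. If it returns *none*, set $p_i\leftarrow p_1$. Otherwise let $p_i$ be the first pool that does not carry the returned label at level $\mathrm{lev}(t_i)$.
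6. Return $(\tau,p_1,|G_{p_1}|,\dots,p_s,|G_{p_s}|)$.

---

**Lemma 7.** *On every small set $G$, Algorithm 1 is well defined and runs in polynomial time. If a labeling $\lambda$ contains all pairs recorded on $G$, the algorithm returns $w_\lambda(G)$.*

*Proof.* The pool $p_0$ exists because the average density of the pools is $|G|/n\le1-\eta$. Since $1-\eta\le\beta_j-\varepsilon$ for all $j$, Lemma 4(3) applies in step 2. The times searched in that step are exactly the checkpoints of the final $\tau$, and a label has been recorded for $\tau$ itself.

Next, the pools required in steps 4 and 5 exist. Suppose that all pools carried the label just recorded for $t_i$. Then $p_0$ would carry it, so step 2 would have recorded a label for $t_i$. As the algorithm has not stopped, it is the same label. But then step 2 would have set the corresponding bit of $\tau$, and $t_i$ would be a past checkpoint.

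Pool $p_1$ fails to carry some label at level $\mathrm{lev}(t_1)$. By Lemma 4(1), for all $i\ge2$,

$$\mu(G_{p_1})<\beta_{\mathrm{lev}(t_1)}\le\beta_{\mathrm{lev}(t_i)}-\varepsilon .$$

So Lemma 4(3) also applies in step 5. There are at most $2k$ searches, and the running time is polynomial.

Now let $\lambda$ contain all recorded pairs. Then the algorithm does not stop early. If $\mathrm{Search}(p,t)$ returns a label, this label is $\lambda(t)$, and pool $p$ holds $t$. Conversely, if pool $p$ holds $t$, then $\lambda(t)$ is a valid label on the list, so the search does not return *none*.

Step 2 therefore sets a bit exactly when the corresponding checkpoint lies in $\Sigma(G)$, and it computes $\tau(G)$. The label in step 4 is $\lambda(t_1)$. Thus steps 4 and 5 compute the open pools of $G$. □

We can now prove the main result.

**Theorem 8.** *LP-TYPE$_\eta$ is UEOPL-hard. More precisely, every line can be transformed into an instance of LP-TYPE$_\eta$ such that every solution of the instance yields a solution of the line. Both transformations take time polynomial in $1/\eta$ and the size of the line. If the line is unique, the instance is genuine.*

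*Proof.* Let $C$ be a circuit that runs Algorithm 1 on small sets and returns 0 on all other sets. If the line is unique, its total labeling contains every valid pair. Lemmas 6 and 7 then show that the instance is genuine.

Now take an arbitrary line and a solution of the instance. The definition of this solution refers to the values of $C$ on at most $n+1$ small sets. Run Algorithm 1 on all of them and collect the recorded pairs. If two different labels appear for one time, they solve the line.

Otherwise the pairs form a labeling $\lambda$, and by Lemma 7 the circuit agrees with $w_\lambda$ on all these sets. By Lemma 6, the solution is not of type (V1) or (V2). It is not of type (V3) either, since such a set would be a basis of size greater than $d$.

So the solution is a set $B$ that no constraint improves under $w_\lambda$. Suppose that $\tau(B)<T$. Step 4 has recorded a label for $\tau(B)+1$, which the open pool $p_1$ does not carry. By Lemma 4(1), this pool is not full. By Lemma 6, a constraint missing from it improves $B$, a contradiction.

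Hence $\tau(B)=T$, and the algorithm has recorded a label valid at time $T$. This solves the line. Hardness for UEOPL follows from Lemma 1. □

**Corollary 9.** *Suppose that some polynomial-time algorithm finds an optimal basis of every LP-type problem, given an initial basis and circuits for the two primitives. Then the P-matrix linear complementarity problem, and sink finding in unique sink orientations given by circuits, can be solved in polynomial time. Under the assumptions of Theorem 2, no such algorithm exists, even a randomized or nonuniform one that is also given a circuit for the valuation of all small sets.*

*Proof.* For a genuine instance, circuits for the primitives can be built from $C$, and the empty set is a basis. By Theorem 8, the algorithm therefore solves all unique lines. The two named problems reduce to UniqueEOPL under promise-preserving reductions [8], so the first claim follows from Lemma 1. The second follows from Theorem 2. □

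The reduction uses $\mathrm{valid}$ and $\mathrm{next}$ only as oracles. This gives an unconditional by-product, proved in the appendix. We have not optimized its exponent.

**Corollary 10.** *Fix $\eta$. For infinitely many $n$, every randomized algorithm that solves all LP-type problems with $n$ constraints and dimension at most $\eta n$ with probability at least $1/2$ needs $2^{\Omega(n^{1/16})}$ queries. Here a query may ask for the value of any set of at most $(1-\eta)n$ constraints.*

## 6. Conclusion

The axioms that make strategy improvement correct are strong enough for subexponential algorithms. Theorem 8 shows that they do not give polynomial algorithms unless all unique lines can be solved in polynomial time, however easy the subproblems are to evaluate. Some assumption is unavoidable here, since the problem lies in PLS. The same hardness holds for frameworks that generalize LP-type problems, such as violator spaces [12].

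Our instances are not games, and they are degenerate, since a pool may contain many different carriers of one label. We have therefore not proved hardness for LP-type problems with unique bases, or for acyclic unique sink orientations, where every vertex of a cube must be evaluated. Our valuation cannot be decoded when all pools are nearly full, so the latter problem seems to need a further idea. We also leave open whether LP-TYPE$_\eta$ belongs to UEOPL.

## A. Appendix

An instance of UniqueEOPL [8] consists of circuits $S,P:\{0,1\}^\ell\to\{0,1\}^\ell$ and $V:\{0,1\}^\ell\to\{0,\dots,2^k-1\}$ with $P(0^\ell)=0^\ell\ne S(0^\ell)$ and $V(0^\ell)=0$. A solution is one of the following, where the last three are called *violations*.

- **(U1)** A point $x$ with $P(S(x))\ne x$.
- **(UV1)** A point $x$ with $S(x)\ne x$, $P(S(x))=x$ and $V(S(x))\le V(x)$.
- **(UV2)** A point $x\ne0^\ell$ with $S(P(x))\ne x$.
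- **(UV3)** Points $x\ne y$ with $S(x)\ne x$ and $S(y)\ne y$ such that $V(x)=V(y)$ or $V(x)<V(y)<V(S(x))$.

*Proof of Lemma 1.* Call $x$ a *vertex* if $S(x)\ne x$. A vertex $x$ is *inner* if $y=S(x)$ is a vertex with $P(y)=x$ and $V(y)>V(x)$. Otherwise it is *terminal*.

A terminal vertex $x$ yields a solution. Either $x$ is of type (U1) or (UV1), or $y$ is not a vertex and $P(S(y))=x\ne y$, so that $y$ is of type (U1).

Let $\mathrm{valid}(t,x)$ hold if $x$ is a vertex, $V(x)\le t$, and either $x$ is terminal or $t<V(S(x))$. Let $\mathrm{next}(t,x)$ be $x$ if $x$ is valid at time $t+1$, and $S(x)$ otherwise. The label $v_0=0^\ell$ is valid at time 0. If $x$ is valid at time $t$ but not at time $t+1$, then $x$ is inner and $V(S(x))=t+1$, so $S(x)$ is valid at time $t+1$. Thus we have a line.

A label valid at time $T$ is terminal. If two different labels are valid at time $t$, then either one is terminal or, in a suitable order, $V(x)\le V(y)\le t<V(S(x))$. The latter is a solution of type (UV3).

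Finally, suppose that there are no violations. Let $x\ne0^\ell$ be a vertex and let $y=P(x)$. Then $S(y)=x$, so $y\ne x$ and $y$ is a vertex. Moreover $V(y)<V(x)$, so $y$ is inner. By induction on $V$, every vertex is reached from $0^\ell$ through inner vertices. The vertices therefore form one path of increasing potential, on which only the last vertex is terminal. Their intervals of validity are disjoint, so the line is unique. □

*Proof of Corollary 10.* We use the usual argument for random lines; compare [14]. Let $\ell=2k$, fix $v_0$, and choose $v_1,\dots,v_T$ independently and uniformly. A *call* $(t,v)$ reports whether $v=v_t$. If so, and if $t<T$, it also reveals $v_{t+1}$. Calls implement both $\mathrm{valid}$ and $\mathrm{next}$. The resulting instance is genuine and has $m=O(k^2)$, $q=O(k^5)$ and $n=O(k^{16})$.

Algorithm 1 makes at most $4km/\varepsilon^2+1\le n$ calls. An algorithm that finds an optimal basis with $Q$ queries therefore gives one that finds $v_T$ with at most $M=(Q+1)n$ calls.

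Suppose that $M<T$, and treat the output as one further call. Say that a call is *lucky* if it names the correct label of a time whose label has not been revealed, where $v_0$ counts as revealed. Without lucky calls, labels are revealed in order and at most one per call, so the algorithm fails.

Consider the modified run in which all calls about unrevealed labels are answered negatively. It agrees with the real run until the first lucky call. In the modified run, each unrevealed label is uniform and independent of the answers so far. Hence the probability of a lucky call is at most $(M+1)2^{-2k}\le2^{-k}$.

For $k\ge2$, success with probability $1/2$ thus requires $(Q+1)n\ge2^k-1$. □
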